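\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\hy}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}

\begin{document}

\title[A maximum principle for fibered 3-manifolds]
{Hyperbolic structures on fibered 3-manifolds\\ by a maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Thurston's theorem (\ref{main}) that a 3-manifold
fibering over the circle with pseudo-Anosov monodromy $\phi$ is hyperbolic.
Boundary and non-orientable manifolds are allowed. The main step
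(\ref{maximum}) replaces the double limit theorem. A quasi-Fuchsian group
whose two ends differ by $\phi^n$ is uniformly bounded in each of the markings
$1,\phi,\dots,\phi^n$, because the worst marking would otherwise degenerate to
a tree with a bounded $\phi$-orbit. A counting argument shows that there is no
such tree. The same bound reduces the rigidity of the limit to Lebesgue's
density theorem.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

The purpose of this paper is to give a simpler proof of the following theorem
of Thurston \cite[Theorem 0.1]{Th2}.

\begin{theorem}[Geometry of mapping tori]\label{main}
Let $M$ be a compact connected $3$-manifold, possibly non-orientable and
possibly with boundary. Suppose that $M$ is a bundle over the circle whose
fiber has negative Euler characteristic. Then at least one of the following
holds.
\begin{description}
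\item[(i)] The interior of $M$ is Seifert fibered over a hyperbolic
$2$-orbifold and carries a complete $\hy^2\times\R$ structure of finite volume.
\item[(ii)] $M$ contains a two-sided incompressible torus (or Klein bottle, if
$M$ is non-orientable) that is not boundary parallel. Cutting along it leaves
bundles with simpler fibers.
\item[(iii)] The interior of $M$ carries a complete hyperbolic structure of
finite volume.
\end{description}
The first two can hold together. The third is incompatible with each of them.
\end{theorem}

The wording of (ii) makes explicit two points that \cite{Th2} leaves tacit.
The surface need not separate, and Klein bottles have to be admitted, as the
double of the Gieseking manifold shows.

The substance of the theorem is that (iii) holds when the monodromy $\phi$ is
pseudo-Anosov. The first examples were J{\o}rgensen's \cite{Jor2}. Thurston's
proof (\cite{Th2}, see also \cite{Sul} and \cite{McM}) takes a limit of
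quasi-Fuchsian groups whose ends are pushed apart by powers of $\phi$. The limit
exists by the double limit theorem, which rests on the uniform injectivity and
efficiency of pleated surfaces and on the continuity of the length of
laminations. The Ahlfors finiteness theorem and Sullivan's rigidity theorem then
show that $\phi$ acts on the limit by an isometry.

Otal \cite{Otal} replaced pleated surfaces by $\R$-trees; see also the books
\cite{Kap} and \cite{Hub} and the survey \cite{Lec}. His proof needs Skora's
theorem, the realization of train tracks in trees, an estimate carrying such
realizations back to $\hy^3$, and length estimates near the boundary of
Teichm\"uller space. Brock and Bromberg \cite{BB} gave a third proof for closed
fibers, using harmonic deformations and the geometry of the curve complex. The
theorem is also a case of Perelman's geometrization theorem.

We use the same quasi-Fuchsian groups as Thurston, but look at all their
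markings at once. Let $\rho_n$ be the group whose ends differ by $\phi^n$. Among
the representations $\rho_n\phi^k$, $0\le k\le n$, the first and last are
bounded. Choose the largest. If it is unbounded as $n\to\infty$, it degenerates
to an action on a tree. By maximality, every curve $\gamma$ has the property
that the lengths of $\phi^j\gamma$ in this tree are bounded over all $j\in\Z$.
This cannot happen for a pseudo-Anosov map.

The contradiction thus takes place entirely in the tree and involves only
closed curves. No lamination is ever realized, or even measured, in a
3-manifold. The conclusion is also stronger than the existence of one limit: the
whole convex core is swept out by uniformly Lipschitz surfaces. This makes
the theorems of Ahlfors and Sullivan unnecessary. We do not obtain the general
double limit theorem.

The standard results we quote are stated in \S\ref{groups} and
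\S\ref{monodromy}, apart from Waldhausen's theorem, which is stated in
\S\ref{tori}. The fact about trees is proved from scratch in \S\ref{trees}; a
reader content to quote Skora's theorem can go straight to Corollary
\ref{no bounded tree}. The maximum principle and the sweepout are in
\S\ref{markings}, and the proof is completed in \S\ref{tori}.

Several ingredients have a history. The passage to a limit of quasiconformal
maps is Thurston's, and the use of trees is due to Morgan and Shalen \cite{MS}
and to Otal. Theorem \ref{lamination} is a form of the theorem of Morgan--Otal
\cite{MO} and Skora \cite{Sk}. Our proof of it plays branching against
polynomial growth, an idea familiar from Skora's work and from Rips theory
\cite{GLP}, and it counts walks in the manner of \cite{AHL}. A different recent
approach to Skora's work, through geodesic currents, is in \cite{MGT}. The
sweepout is an elementary case of Thurston's interpolation of surfaces (see
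\cite{Can}). The magnification at a density point goes back to Mostow and
Sullivan, and we use it as McMullen does \cite{McM}. The maximum principle is
related to the flaring condition of Bestvina and Feighn \cite{BF}, and in
spirit to the much deeper a priori bounds of Minsky \cite{Min} and Bowditch
\cite{Bow}. To our knowledge it has not been used before to prove
Theorem \ref{main}.

\section{Surface groups and their degenerations}\label{groups}

After passing to a finite cover of the base circle, without changing $M$, we
may assume that the fiber is connected. Give its interior $S$ a complete
hyperbolic metric of finite area, and write $S=U/\Gamma$, where $U$ is the upper
half-plane. Conformal, quasiconformal and M\"obius maps are allowed to reverse
orientation. Thus $\Gamma$ acts on the sphere by M\"obius maps commuting with
$z\mapsto\bar z$. Every virtually abelian subgroup of $\Gamma$ is cyclic.

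Fix a finite symmetric generating set $\Sigma$ of $\Gamma$, and base points
$y_0\in U$ and $o\in\hy^3$. A representation $\sigma:\Gamma\to\Isom\hy^3$ is
{\it admissible} if it is discrete and faithful and sends nontrivial peripheral
elements to conjugates of $z\mapsto z+1$. Its {\it size} is
$$\delta(\sigma)=\inf_{x\in\hy^3}\ \max_{s\in\Sigma}\ d(x,\sigma(s)x).$$
Write $\ell_\sigma(\gamma)$ for the translation length of $\sigma(\gamma)$.

The stabilizer in $\sigma(\Gamma)$ of a point at infinity is virtually abelian,
hence cyclic. To each primitive peripheral element $P$ we attach the horoball
$\{x:d(x,\sigma(P)x)<\epsilon\}$, and we call these {\it the horoballs of
$\sigma$}. By the Margulis lemma we can fix a universal $\epsilon$ so that
distinct horoballs are at distance at least $1$. The next two theorems are also
standard applications of the Margulis lemma; see \cite{Kap}.

\begin{theorem}[Bounded groups; Chuckrow \cite{Ch}, J{\o}rgensen \cite{Jor1}]
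\label{compact}
The set $\K(C)$ of admissible $\sigma$ with $d(o,\sigma(s)o)\le C$ for all
$s\in\Sigma$ is compact. There is $\eta=\eta(C)>0$ such that
$d(o,\sigma(\gamma)o)\ge\eta$ for all $\sigma\in\K(C)$ and $\gamma\ne1$.
\end{theorem}

\begin{theorem}[Unbounded groups; Morgan--Shalen \cite{MS}, Bestvina \cite{Bes},
Paulin \cite{Pau}]\label{degenerate}
Let $\sigma_i$ be admissible, with $\delta(\sigma_i)\to\infty$. Then $\Gamma$
acts isometrically on an $\R$-tree $T$, with no global fixed point and with
cyclic arc stabilizers, so that along a subsequence
$\ell_{\sigma_i}(\gamma)/\delta(\sigma_i)$ tends to the translation length
$\ell_T(\gamma)$ for every $\gamma\in\Gamma$.
\end{theorem}

In this limit peripheral elements have length zero, so each of them fixes a
point. We call an action {\it small} if it has no global fixed point, its arc
stabilizers are cyclic, and each peripheral element fixes a point.

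We also need the following consequence of Koebe's distortion theorem.

\begin{proposition}[Retraction is Lipschitz \cite{EM}]\label{retraction}
Let $\Omega$ be the complement of a Jordan curve in the sphere, and let
$H\subset\hy^3$ be the convex hull of the curve. The nearest point retraction
$r:\hy^3\cup\Omega\to H$ is continuous and maps $\Omega$ onto $\partial H$. It
is $1$-Lipschitz on $\hy^3$, and $4$-Lipschitz for the Poincar\'e metric on each
component of $\Omega$.
\end{proposition}

Represent the monodromy by a diffeomorphism of $S$ that is isometric near the
cusps. A lift $\Phi:U\to U$ is bi-Lipschitz, and extends by reflection to a
$K$-quasiconformal map of the sphere for some $K$. Define the automorphism
$\phi$ of $\Gamma$ by $\Phi\gamma=\phi(\gamma)\Phi$. Then
$\pi_1M=\Gamma\rtimes_\phi\Z$.

Let $n\ge1$. The measurable Riemann mapping theorem \cite{AB} gives a
quasiconformal homeomorphism $w_n$ of the sphere such that $w_n$ is conformal on
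the lower half-plane and $w_n\Phi^n$ is conformal on $U$. The conformal
structure prescribed in this way is $\Gamma$-invariant. Hence
$$\rho_n(\gamma)=w_n\gamma w_n^{-1}$$
is an admissible representation. Let $\Omega_n$ be the complement of its limit
set $w_n(\R\cup\infty)$, and let $H_n$ be the convex hull of the limit set.

\begin{proposition}[Two bounded ends \cite{Bers}, \cite{Th2}]\label{ends}
\
\begin{description}
\item[(a)] The maps $F_0(y)=r(w_n(\bar y))$ and $F_n(y)=r(w_n\Phi^n(y))$ from
$U$ to $H_n$ are $4$-Lipschitz, and are equivariant for $\rho_n$ and
$\rho_n\phi^n$ respectively. Their images cover $\partial H_n$. In particular
$\delta(\rho_n)$ and $\delta(\rho_n\phi^n)$ are bounded independently of $n$.
\item[(b)] The map $h_n=w_n\Phi w_n^{-1}$ is $K$-quasiconformal, and
$h_n\rho_n(\gamma)h_n^{-1}=\rho_n(\phi\gamma)$.
\end{description}
\end{proposition}

\begin{proof}[Proof of \ref{ends}]
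Part (a) follows from \ref{retraction}; to bound the sizes, use the points
$F_0(y_0)$ and $F_n(y_0)$. For (b), note that
$h_n=(w_n\Phi^n)\Phi(w_n\Phi^n)^{-1}$. So $h_n$ is conformally conjugate to
$\Phi$ on each component of $\Omega_n$. The limit set is a quasicircle, and has
measure zero.
\end{proof}

\section{The three kinds of monodromy}\label{monodromy}

\begin{theorem}[Nielsen--Thurston classification]\label{classification}
Every homeomorphism of $S$ is isotopic to one that has finite order, or
preserves a nonempty system of disjoint essential non-peripheral simple closed
curves, or is pseudo-Anosov.
\end{theorem}

See \cite{Th1} and \cite{FLP}, and \cite{Wu} for non-orientable surfaces. No
positive power of a pseudo-Anosov map induces an inner automorphism of $\Gamma$.
We use only one other property of these maps. Measured laminations will always
have compact support in $S$.

\begin{proposition}[No bounded lamination \cite{FLP}]\label{escape}
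Let $S$ be orientable and $\phi$ pseudo-Anosov. If $\mu$ is a nonzero measured
lamination and $\gamma$ is an essential non-peripheral simple closed curve, then
the intersection numbers $i(\mu,\phi^j\gamma)$, $j\in\Z$, are unbounded.
\end{proposition}

Indeed, if $\lambda>1$ is the stretch factor, then
$\lambda^{-j}\phi^{j}\gamma$ and $\lambda^{-j}\phi^{-j}\gamma$ converge, as
$j\to+\infty$, to positive multiples of the two invariant laminations. At least
one of these has positive intersection number with $\mu$.

The routine part of Theorem \ref{main} can be settled now.

\begin{proposition}[The other two cases]\label{routine}
If the monodromy has finite order then (i) holds, and if it preserves a system
of curves as in \ref{classification} then (ii) holds. Each of (i) and (ii) is
incompatible with (iii).
\end{proposition}

\begin{proof}[Proof of \ref{routine}]
A map of finite order preserves a complete hyperbolic metric of finite area on
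$S$, lifted from the quotient orbifold. The product metric on $S\times\R$ then
descends to the interior of $M$, and the vertical lines descend to the Seifert
fibers.

The suspension of a periodic curve is a $\pi_1$-injective torus or Klein bottle.
If it is one-sided, replace it by the boundary of a regular neighborhood. The
result is a torus when $M$ is orientable. It carries a non-peripheral element of
$\Gamma$, so it is not boundary parallel. Cutting along it cuts each fiber along
essential curves.

The fundamental group of a hyperbolic $3$-manifold of finite volume has no
infinite cyclic normal subgroup, which rules out (i). Each of its virtually
$\Z^2$ subgroups is peripheral, and a two-sided incompressible surface homotopic
into the boundary is boundary parallel. This rules out (ii).
\end{proof}

The product of a closed surface of genus two with a circle satisfies both (i)
and (ii). From now on, $\phi$ is pseudo-Anosov.

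\section{A lower bound for lengths in a tree}\label{trees}

\begin{theorem}[A lamination below the tree]\label{lamination}
Let $S$ be orientable, and let $\Gamma$ have a small action on an $\R$-tree $T$.
There is a nonzero measured lamination $\mu$ such that
$\ell_T(\gamma)\ge i(\mu,\gamma)$ for every non-peripheral $\gamma\in\Gamma$.
\end{theorem}

The idea is to map a triangulation of $U$ to $T$ and show that the preimage of
almost every point is a single line. If there were two lines, we could jump back
and forth between lines and reach exponentially many places. A small action
leaves room for only polynomially many.

If $S$ is closed, of genus $g$, choose a triangulation with one vertex. That
vertex has degree $D=12g-6\ge18$. If $S$ has cusps, choose an ideal
triangulation. Lift the triangulation to $U$, and let $V$ be its set of vertices
and $Z$ its dual graph. In the cusped case $Z$ is a trivalent tree. In the closed
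case it is the $1$-skeleton of a trivalent tiling of the plane by $D$-gons. In
both cases $\Gamma$ acts on $Z$ freely and cocompactly, and the stable
translation lengths of nontrivial elements have a positive lower bound.

Equivariant maps $f:V\to T$ exist, since peripheral elements have fixed points.
If the edge $e$ of $Z$ is dual to the edge $vw$, put $I_e=[f(v),f(w)]$. We
choose $f$ to minimize the total length of the $I_e$, taken over one edge from
each orbit.

The minimum is attained for the following reason. In the closed case each term
has the form $d(x,\gamma x)=\ell_T(\gamma)+2d(x,A_\gamma)$, where $A_\gamma$ is
the axis or fixed set of $\gamma$. In the cusped case $f(v)$ ranges over the
fixed set $T_v$ of the stabilizer of $v$. Distinct $T_v$ share at most one
point, so each term is $d(f(v),T_w)+d(f(w),T_v)-d(T_v,T_w)$. Either way we are
minimizing sums of distances from a point to finitely many closed subtrees, and
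the search can be confined to a finite subtree.

Call $p\in T$ {\it generic} if it is not an endpoint of any segment, possibly
degenerate, of the form $I_e\cap I_{e'}$ or $I_e\cap\Fix(\gamma)$. This excludes
countably many points. For generic $p$, let $Z_p$ be the union of the edges $e$
with $p\in I_e$. All these $I_e$ pass through $p$ along the same two directions.
The three sides of a triangle map onto a tripod whose center is not $p$, so each
vertex of $Z$ meets zero or two edges of $Z_p$. We call the components of $Z_p$
its {\it leaves}. If $Z_p$ is nonempty, any two elements fixing $p$ fix a common
arc and so commute. Hence the stabilizer of $p$ is cyclic.

\begin{proposition}[Leaves are straight]\label{straight}
Let $p$ be generic.
\begin{description}
\item[(a)] A finite mod $2$ cycle in $Z$ has at most three times as many edges
in $Z_p$ as outside $Z_p$.
\item[(b)] Each leaf of $Z_p$ is a line, and is a quasigeodesic in $U$ with
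constants independent of $p$.
\end{description}
\end{proposition}

\begin{proof}[Proof of \ref{straight}]
Suppose that $S$ is closed. Move $f(v)$ a short distance $t$ toward $p$,
equivariantly. Each edge at $v$ changes the total length by $-t$ if its image
contains $p$, and by at most $t$ otherwise. By minimality, at most half the
sides of any tile lie in $Z_p$.

Now let an embedded cycle enclose $a$ tiles. By Euler's formula it encloses fewer
than $3a$ interior edges, so it has at least $(D-6)a$ edges. At most $Da/2$ of
them lie in $Z_p$, and $D/2\le\frac34(D-6)$. Every mod $2$ cycle is an
edge-disjoint union of embedded cycles, so (a) follows. In particular no leaf is
closed. Applying (a) to the sum of a segment of a leaf and a shortest path with
the same ends, we see that the segment is at most three times as long as the
path. This gives (b).

If $S$ has cusps, then (a) is vacuous and the leaves are lines in a tree. For
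(b) it suffices to show that no leaf makes more than a full turn around an ideal
vertex $v$. Suppose that one does, and let $P$ generate the stabilizer of $v$.
Then $p$ and $Pp$ lie on a common segment issuing from $f(v)$, at the same
distance from $f(v)$. So $P$ fixes $[f(v),p]$, and the image of every edge at
$v$ contains $p$. Moving $f(v)$ toward $p$ then reduces the total length, a
contradiction.
\end{proof}

We give $\bigcup_eI_e$ its length measure.

\begin{proposition}[One leaf]\label{one leaf}
For almost every $p$, the set $Z_p$ has at most one leaf.
\end{proposition}

\begin{proof}[Proof of \ref{one leaf}]
Suppose not. Since $Z$ is countable, there are directed edges $e,e'$ and a set
$E$ of generic points, of positive measure, such that $e$ and $e'$ lie on
different leaves of $Z_p$ for all $p\in E$. Reversing $e'$ if necessary, we may
assume that $e'\notin\Gamma e$. Join the initial vertices of $e$ and $e'$ by a
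path of $b$ edges, and call its translates {\it bridges}. Fix an integer $m>8b$.

A {\it state} is a pair $(c,p)$, where $c$ is a directed edge of $Z$ and
$p\in I_c$ is generic. We picture it at the initial vertex of $c$. The states
modulo $\Gamma$ form a finite union $X$ of intervals, less a countable set. Let
$\theta$ advance each state $m$ edges along its leaf. Let $J$ exchange
$(\gamma e,\gamma p)$ with $(\gamma e',\gamma p)$, for $p\in E$ and
$\gamma\in\Gamma$, and fix all other states. Thus $J$ jumps across a bridge
whenever it can. Both maps are equivariant bijections that leave the coordinate
$p$ unchanged. On $X$ they preserve length measure, and each is given piecewise
by finitely many formulas $t\mapsto\pm t+\mathrm{const}$.

A {\it walk} of length $k$ is a sequence of states $x_0,\dots,x_k$ in which each
$x_{i+1}$ is $\theta x_i$ or $\theta Jx_i$. Let $W_k(x)$ be the number of walks
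of length $k$ starting at $x$. We estimate it in three steps.

\smallskip
{\it There are exponentially many walks.}
Let $A$ be the set of states moved by $J$, and let $\alpha>0$ be the proportion
of $X$ that it occupies. We have
$W_{k+1}=W_k\circ\theta+W_k\circ\theta J$ on $A$, and
$W_{k+1}=W_k\circ\theta$ elsewhere. The inequality of arithmetic and geometric
means gives
$$\log W_{k+1}\ \ge\ \mathbf 1_A\log2+\tfrac12\log (W_k\circ\theta)
+\tfrac12\log (W_k\circ\theta J).$$
Averaging over $X$, we find that the mean of $\log W_k$ is at least
$k\alpha\log2$. So for each $k$ some state $x$ has $W_k(x)\ge2^{\alpha k}$.

\smallskip
{\it Distinct walks of length $k$ from $x$ end on distinct leaves.}
A {\it visit} is an initial portion of a walk from $x$ that is either empty or
ends with a jump. Label it by the leaf on which it lands, using the leaf of $x$
for the empty visit. The visits form a tree, in which each visit is adjacent to
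those obtained from it by running forward and making one more jump. The labels
of adjacent visits are distinct leaves, joined by a bridge. The bridges by which
a given visit is entered and left are attached to its leaf at points at least
$m$ apart along the leaf.

A walk of length $k$ is determined by its last visit, so it suffices to show
that no two visits have the same label. Otherwise, take such a pair at the least
possible distance $q\ge2$ in the tree of visits. The $q-1$ visits between them
have labels different from each other and from the repeated label. We obtain a
closed path in $Z$ made of $q$ bridges, a segment of length at least $m$ on each
of the $q-1$ intermediate leaves, and a segment of the repeated leaf. Reduced
mod $2$, it has at least $(q-1)m-qb$ edges in $Z_p$ and at most $qb$ edges
outside. By \ref{straight}(a), $(q-1)m\le4qb$. This contradicts $m>8b$.

\smallskip
{\it There are only polynomially many endpoints.}
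Let $x$ have coordinate $t$ in $X$. The coordinate of the end of a walk of length
$k$ is $\pm t$ plus an integer combination of finitely many fixed constants,
with coefficients $O(k)$. So the number of $\Gamma$-orbits of end states is
bounded by a polynomial in $k$. Two end states in the same orbit differ by an
element of the cyclic stabilizer of $p$, and they are at most $2k(m+b)$ apart in
$Z$. Since translation lengths in $Z$ are bounded below, each orbit contains
$O(k)$ end states. All these bounds are independent of $x$.

\smallskip
For large $k$ the three estimates are inconsistent.
\end{proof}

\begin{proof}[Proof of \ref{lamination}]
For almost every $p\in\bigcup I_e$, the set $Z_p$ is a single line, at uniformly
bounded distance from a geodesic $g_p$ of $U$. These lines can be drawn
disjointly in $U$, by folding each triangle onto its tripod and taking the
preimage of $p$. So no two of the $g_p$ cross.

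Push the length measure forward by $p\mapsto g_p$. The result is a
$\Gamma$-invariant measure $\mu$ on geodesics. It is locally finite, because the
$g_p$ meeting a given compact set come from finitely many $I_e$. It is nonzero,
because $f$ is not constant. The $g_p$ stay near $Z$, so they project into a
compact part of $S$. Thus $\mu$ is a nonzero measured lamination.

Take $v\in V$ and a point $y$ on the axis of $\gamma$. The set of $p$ for which
$g_p$ crosses the axis between $y$ and $\gamma^ky$ has measure
$k\,i(\mu,\gamma)+O(1)$. Discard those for which $g_p$ passes near the segment or
ray from $y$ to $v$, or near its image under $\gamma^k$. Their measure is bounded
independently of $k$, since $\mu$ has compact support.

For each remaining $p$, the line $Z_p$ separates $v$ from $\gamma^kv$. An edge
path between these vertices therefore maps to a path in $T$ that passes through
$p$ an odd number of times, always between the same two directions. Hence
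$p\in[f(v),\gamma^kf(v)]$, and
$$d(f(v),\gamma^kf(v))\ge k\,i(\mu,\gamma)-O(1).$$
Divide by $k$ and let $k\to\infty$.
\end{proof}

\begin{corollary}[No bounded tree]\label{no bounded tree}
For any small action of $\Gamma$ on an $\R$-tree $T$, there is
$\gamma\in\Gamma$ for which the lengths $\ell_T(\phi^j\gamma)$, $j\in\Z$, are
unbounded.
\end{corollary}

\begin{proof}[Proof of \ref{no bounded tree}]
If $S$ is orientable, combine \ref{lamination} with \ref{escape}. Otherwise pass
to the orientable double cover. The monodromy lifts to a pseudo-Anosov map. The
restricted action is still small, since a group with a finite orbit in a tree
has a fixed point.
\end{proof}

\section{A uniform bound for the intermediate markings}\label{markings}

\begin{theorem}[Maximum principle]\label{maximum}
There is a constant $B$ such that $\delta(\rho_n\phi^k)\le B$ whenever
$0\le k\le n$.
\end{theorem}

\begin{proof}[Proof of \ref{maximum}]
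For each $n$, choose $k_n\in[0,n]$ to maximize $\delta(\rho_n\phi^k)$, and put
$\sigma_n=\rho_n\phi^{k_n}$. Suppose that $\delta(\sigma_n)\to\infty$ along a
subsequence.

Composing a representation with $\phi^{\pm1}$ multiplies its size by at most a
constant, namely the greatest word length of an element of
$\phi^{\pm1}(\Sigma)$. The sizes at $k=0$ and $k=n$ are bounded, by \ref{ends}.
Therefore $k_n\to\infty$ and $n-k_n\to\infty$.

Fix $j\in\Z$ and an element $\gamma$, of word length $|\gamma|$. For large $n$ we
have $0\le k_n+j\le n$, so
$$\ell_{\sigma_n}(\phi^j\gamma)\le|\gamma|\,\delta(\sigma_n\phi^j)
\le|\gamma|\,\delta(\sigma_n).$$
The small action provided by \ref{degenerate} thus satisfies
$\ell_T(\phi^j\gamma)\le|\gamma|$ for all $j$ and $\gamma$. This contradicts
\ref{no bounded tree}.
\end{proof}

We next turn this bound into a description of the convex hull $H_n$. All
constants below are independent of $n$.

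\begin{proposition}[Lipschitz surfaces fill the hull]\label{sweep}
There is a constant $L$ with the following properties.
\begin{description}
\item[(a)] For $0\le k\le n$ there is an $L$-Lipschitz
$\rho_n\phi^k$-equivariant map $F_k:U\to H_n$. The maps $F_0$ and $F_n$ are those
of \ref{ends}.
\item[(b)] Every point of $H_n$ is in the image of an $L$-Lipschitz map
$U\to H_n$ that is equivariant for one of the $\rho_n\phi^k$.
\end{description}
\end{proposition}

\begin{proof}[Proof of \ref{sweep}]
(a) Let $0<k<n$. By \ref{maximum}, there is a point $x$ moved at most $B+1$ by
the generators under $\rho_n\phi^k$. Truncate the cusps of $S$ along horocycles,
and fix a smooth triangulation of what remains, with one vertex on each boundary
circle. Send a fixed lift of each vertex to $x$, and extend equivariantly. Send
interior edges to geodesic segments, and boundary edges to arcs of horocycles
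invariant under the corresponding parabolic elements. All these arcs have
bounded length. Fill in the triangles by coning. Send each ray running out a
cusp isometrically to a ray toward the corresponding parabolic fixed point. The
result is uniformly Lipschitz. Compose it with $r$ to obtain $F_k$.

(b) The maps $E_k=F_k\Phi^{-k}$ are all $\rho_n$-equivariant. Join $E_k$ to
$E_{k+1}$ by the geodesic homotopy $E_t$, $k\le t\le k+1$, which stays in $H_n$.
Then $E_t\Phi^k$ is the geodesic homotopy from $F_k$ to $F_{k+1}\Phi^{-1}$. It is
$\rho_n\phi^k$-equivariant, and it is uniformly Lipschitz in $y$ because distance
in $\hy^3$ is convex. After enlarging $L$, it remains to show that the images of
the $E_t$ cover $H_n$.

We have $E_0(y)=r(w_n(\bar y))$ and $E_n(y)=r(w_n(y))$. Extend the homotopy to
$t\in[-\infty,\infty]$ along the rays from these two points to $w_n(\bar y)$ and
$w_n(y)$. These rays meet $H_n$ only at their initial points. We obtain a map of
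connected manifolds with boundary
$$S\times[-\infty,\infty]\longrightarrow(\hy^3\cup\Omega_n)/\rho_n(\Gamma)$$
which is a homeomorphism between the boundaries. It is proper: as $y$ goes out a
cusp, the point $r(E_t(y))$ is moved arbitrarily little by a parabolic element,
uniformly in $t$. The map therefore has degree one mod $2$, and is onto.
\end{proof}

\begin{corollary}[Bounded generators everywhere]\label{everywhere}
There is a constant $C$ such that, if $x\in H_n$ lies outside the horoballs of
$\rho_n$, then some admissible representation $\sigma$ with image
$\rho_n(\Gamma)$ has $d(x,\sigma(s)x)\le C$ for all $s\in\Sigma$.
\end{corollary}

\begin{proof}[Proof of \ref{everywhere}]
Write $x=F(y)$, with $F$ as in \ref{sweep}(b). Every primitive peripheral element
moves $y$ at least $\epsilon/L$. So $y$ is within bounded distance of
$\gamma y_0$ for some $\gamma\in\Gamma$. Take
$\sigma(s)=\rho_n\phi^k(\gamma s\gamma^{-1})$.
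\end{proof}

Put $x_{n,k}=F_k(y_0)\in H_n$. Enlarge $C$ so that the generators move $x_{n,k}$
at most $C$ under $\rho_n\phi^k$, and let $\eta=\eta(C)$ be as in \ref{compact}.

\begin{proposition}[Deep points]\label{deep}
The distances $d(x_{n,k},\partial H_n)$ are unbounded.
\end{proposition}

\begin{proof}[Proof of \ref{deep}]
Suppose that they are all less than $R$. Then $x_{n,k}$ is within $R$ of a point
$F_j(y)$, where $j$ is $0$ or $n$. Every parabolic element moves $x_{n,k}$ at
least $\eta$, so it moves $F_j(y)$ by at least an amount depending only on $\eta$
and $R$. As $F_j$ is Lipschitz, $y$ lies within bounded distance of $\Gamma y_0$.
Hence there is $g\in\rho_n(\Gamma)$ with $d(gx_{n,k},x_{n,j})\le R'$, where $R'$
is independent of $n$ and $k$.

The elements $g\,\rho_n\phi^k(s)\,g^{-1}$, $s\in\Sigma$, then move $x_{n,j}$ at
most $C+2R'$. The orbits of $x_{n,0}$ and $x_{n,n}$ are $\eta$-separated, so the
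number of such elements of $\rho_n(\Gamma)$ is bounded independently of $n$. For
large $n$, two different values of $k$ must give the same $\Sigma$-tuple. Then a
positive power of $\phi$ is inner, which is false.
\end{proof}

\section{The hyperbolic structure}\label{tori}

\begin{theorem}[The monodromy becomes an isometry]\label{isometry}
There are an admissible representation $\sigma$ and an isometry $h$ of $\hy^3$
such that $h\sigma(\gamma)h^{-1}=\sigma(\phi\gamma)$ for all $\gamma\in\Gamma$.
\end{theorem}

\begin{proof}[Proof of \ref{isometry}]
Choose a sequence of points $x_{n,k}$ whose distances from $\partial H_n$ tend to
infinity, and conjugate so that each of them is $o$. The representations
$\rho_n\phi^k$ become a sequence $\sigma_i\in\K(C)$, and their convex hulls
eventually contain any given compact subset of $\hy^3$. The maps of
\ref{ends}(b) become $K$-quasiconformal maps $h_i$ with
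$h_i\sigma_i(\gamma)h_i^{-1}=\sigma_i(\phi\gamma)$. We pass to subsequences
freely. By \ref{compact}, $\sigma_i$ converges to an admissible $\sigma$.

Take three pairwise non-commuting elements $\gamma_1,\gamma_2,\gamma_3$ of
$\Gamma$, and a fixed point on the sphere of each $\sigma_i(\gamma_j)$. The map
$h_i$ carries these points to fixed points of the $\sigma_i(\phi\gamma_j)$. Both
triples converge to triples of distinct points, since non-commuting elements of
$\sigma(\Gamma)$ have no common fixed point. By the compactness of normalized
$K$-quasiconformal maps, $h_i$ converges uniformly to a quasiconformal
homeomorphism $h$, and $h\sigma(\gamma)h^{-1}=\sigma(\phi\gamma)$. We must show
that $h$ is M\"obius.

Let $\nu$ be the Beltrami coefficient of the conformal structure pulled back by
$h$, and let $\mathcal G$ be the group of M\"obius maps preserving $\nu$. If
$g_i\in\sigma_i(\Gamma)$ converge to $g$ along a subsequence, then
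$hgh^{-1}=\lim h_ig_ih_i^{-1}$ is M\"obius. Thus $g\in\mathcal G$.

In the ball model centered at $o$, the horoballs of $\sigma_i$ are disjoint
Euclidean balls, so the $j$th largest has radius at most $j^{-1/3}$. We may
assume that the $j$th largest converges for each $j$. No limit is all of
$\hy^3$, because $o$ is moved at least $\eta$ by every nontrivial element. The
limits that are not points form a countable family $\mathcal B$ of closed
horoballs, at distance at least $1$ from each other. (If $S$ is closed,
$\mathcal B$ is empty.) For large $i$, a given point $x$ outside
$\bigcup\mathcal B$ lies in the convex hull for $\sigma_i$ and outside the
horoballs of $\sigma_i$. Applying \ref{everywhere} and \ref{compact}, we conclude:
\begin{quote}
$(*)$ for every $x\in\hy^3\setminus\bigcup\mathcal B$ there is an admissible
representation $\Gamma\to\mathcal G$ under which the generators move $x$ at
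most $C$.
\end{quote}

Now use the upper half-space model, with $o=(0,1)$. Let $\xi\in\C$ be a Lebesgue
point of $\nu$ that is not the center of a member of $\mathcal B$. The vertical
line over $\xi$ contains points $(\xi,t_j)$ outside $\bigcup\mathcal B$ with
$t_j\to0$. Apply $(*)$ at these points, and conjugate by
$z\mapsto(z-\xi)/t_j$. We obtain representations $\tau_j\in\K(C)$ preserving the
coefficients $\nu(\xi+t_jz)$. These coefficients converge in $L^1_{\rm loc}$ to
the constant $\nu(\xi)$. A subsequence of the $\tau_j$ converges to an admissible
$\tau$, which therefore preserves this constant coefficient.

If $\nu(\xi)\ne0$, then $\tau(\Gamma)$ preserves a field of parallel lines on
$\C$. It must then fix $\infty$, the only singular point of that field. This is
impossible, since $\Gamma$ is not cyclic. Hence $\nu=0$ almost everywhere, and
$h$ is M\"obius.
\end{proof}

The last step is the usual one. We use the theorem of Waldhausen \cite{Wal},
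extended to non-orientable manifolds by Heil \cite{Heil} (see
\cite[Chapter 13]{Hem}): a homotopy equivalence between compact,
$P^2$-irreducible, sufficiently large $3$-manifolds which restricts to a
homeomorphism of the boundaries is homotopic to a homeomorphism.

\begin{proof}[Proof of \ref{main}]
By \ref{classification} and \ref{routine}, it remains to prove (iii) for
pseudo-Anosov $\phi$. The pair $(\sigma,h)$ of \ref{isometry} defines an action
of $G=\pi_1M=\Gamma\rtimes_\phi\Z$ on $\hy^3$.

The kernel of this action meets $\Gamma$ trivially, so it centralizes $\Gamma$.
No positive power of $\phi$ is inner, so the kernel is trivial. The image is
discrete: an element close to the identity that normalizes the discrete group
$\sigma(\Gamma)$ commutes with its generators, and is therefore the identity.
Since $G$ is torsion-free, $N=\hy^3/G$ is a complete hyperbolic manifold.

The group $G$ permutes the horoballs of $\sigma$. The stabilizer of the horoball
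of $P$ is the normalizer of $\langle P\rangle$ in $G$, which is the fundamental
group of the corresponding torus or Klein bottle in $\partial M$. The horoballs
thus project to cusp neighborhoods with closed cross-sections, one for each
component of $\partial M$. Let $N_0$ be their complement in $N$.

Both $M$ and $N_0$ are aspherical, and their fundamental groups and boundary
subgroups correspond. So there is a homotopy equivalence $M\to N_0$ which is a
homeomorphism of the boundaries. It follows that
$$H_3(N_0,\partial N_0;\Z/2)\cong H_3(M,\partial M;\Z/2)\ne0.$$
Hence $N_0$ is compact, and $N$ has finite volume.

The manifolds $M$ and $N_0$ are $P^2$-irreducible, since their interiors are
covered by $\R^3$. They are sufficiently large, since $G$ maps onto $\Z$. By the
theorem of Waldhausen and Heil they are homeomorphic, and so the interior of $M$
is homeomorphic to $N$.
\end{proof}

\end{document}
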